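\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title[First integrals and focal values: the cubic case]{First integrals and focal values of a germ of foliation:\\ the cubic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textit{Abstract.} {\footnotesize We prove that the Bautin ideal of the general cubic vector field is generated by the iterates of the first focal value under one explicit derivation. Hence the first focal value which belongs to the ideal of the preceding ones ends the computation. This gives a terminating algorithm for the center problem in degree three, and explicit upper bounds for the order of a weak focus and for the number of small limit cycles. The derivation comes from a geometric criterion, valid at any isolated singularity: a cubic one-form has a holomorphic first integral with an isolated critical point exactly when it extends, through cubic forms, to a foliation in dimension three which is regular at that point.}

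\section*{Introduction}

Malgrange's Galois envelope \cite{Mal2} ranks the germs of foliations of $(\C^2,0)$ according to the transcendence of their first integrals \cite{Cas}. In \cite{Paul}, E. Paul asked for necessary and sufficient criteria which locate a given germ in this ranking. For the perturbations of a quasi-homogeneous hamiltonian he obtained a geometric criterion, based on holonomy, and an algorithmic one, based on finitely many formal series read on a normal form. The germs with a holomorphic first integral are those for which these series vanish.

A criterion of this kind detects an obstruction after finitely many terms, but it does not say when to stop if none appears. For polynomial vector fields this leaves two questions:\\
- can one decide, in a finite number of steps, that a given field has a local first integral?\\
- how many terms must be computed for the fields of a given degree?

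For the hamiltonian $xy$ these questions form the center problem of Poincar\'e. We answer them in degree three. A cubic field with a singular point whose eigenvalues are opposite and non zero can be written, after a complex affine change of coordinates and multiplication by a constant, as $X=N\partial_x-M\partial_y$ with
\begin{align*}
N&=x+a_0x^2+a_1xy+a_2y^2+A_0x^3+A_1x^2y+A_2xy^2+A_3y^3,\\
M&=y+b_0y^2+b_1xy+b_2x^2+B_0y^3+B_1xy^2+B_2x^2y+B_3x^3.
\end{align*}
This covers the real weak foci and linear type centers. Let $\RR$ be the ring of polynomials over $\Q$ in these fourteen coefficients. There are a unique series $F=xy+\cdots$ in $\RR[[x,y]]$, free of the monomials $(xy)^j$ for $j\geq2$, and unique elements $g_k$ of $\RR$ such that
$$X(F)=\sum_{k\geq1}g_k\,(xy)^{k+1}.$$
The $g_k$ are the \textit{focal values}. The origin is a \textit{center} when all of them vanish. Otherwise it is a \textit{weak focus}, whose \textit{order} is the index of the first non zero one. We put $I_k=(g_1,\dots,g_k)$. The union $I$ of these ideals is the \textit{Bautin ideal}. We refer to \cite{RS} for these classical notions.

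Quadratic centers were classified by Dulac \cite{Dul}, and Bautin \cite{Bau} proved that three focal values generate the ideal in that case. Sibirskii \cite{Sib} treated the cubic fields without quadratic terms. Many other cubic subfamilies have been solved since; see \cite{RS}, and \cite{LLCY} for a recent example. The usual method is to compute some focal values, and then to find a first integral or a symmetry on each component of their zero set. For the whole cubic family, \.Zo\l\k{a}dek \cite{Zol1} conjectured that these two mechanisms account for all the centers. Eleven focal values are known to be insufficient \cite{BK}, and twelve small limit cycles can occur \cite{GGT}, one more than in \cite{Zol2}. In the other direction, Hilbert's basis theorem gives $I=I_k$ for some $k$, and a uniform bound on the number of limit cycles in each degree has recently been announced \cite{OAI}. To our knowledge no numerical upper bound was available for $k$, for the order of a cubic weak focus or for its cyclicity, nor any procedure proved to terminate.

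\medskip

We start with a geometric criterion. Let us call a germ of one-form $\omega$ \textit{integrable} if $\omega=u\,df$, where $u$ and $f$ are holomorphic and $u(0)\neq0$. We prove in theorem \ref{geom} and corollary \ref{decide}:

\medskip
\textbf{Theorem 1.} \textit{Let $\omega$ be a polynomial one-form of degree $d\leq3$, with coprime coefficients which vanish at the origin. Its germ is integrable if and only if there exists a form $\omega_t+h_t\,dt$, formal in $t$, which satisfies the Frobenius condition, with
$$\omega_0=\omega,\qquad \deg\omega_t\leq d,\qquad \deg h_t\leq d+1,\qquad h_0(0)\neq0.$$
For forms with algebraic coefficients, this property is decidable.}
\medskip

The content of this statement is that the degrees stay bounded. At a center, the family $\omega_t$ is therefore a curve in the space of cubic fields. Such curves can be chosen to be the trajectories of a single polynomial vector field, which gives the main result of this paper (theorem \ref{rec} and corollary \ref{stop}):

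\medskip
\textbf{Theorem 2.} \textit{There is an explicit derivation $\xi$ of $\RR$, with coefficients of degree at most three, such that for every $k\geq1$
$$\xi(g_k)\equiv(k+2)\,g_{k+1}\pmod{I_k}.$$
Hence the Bautin ideal is generated by $g_1,\ \xi(g_1),\ \xi^2(g_1),\dots$, and if $g_{k+1}$ belongs to $I_k$ then $I=I_k$.}
\medskip

Thus the Bautin ideal and the center variety of cubic fields are computed by an algorithm which terminates, and which never has to find a first integral. Known estimates for polynomial vector fields then give numerical bounds (theorems \ref{order} and \ref{index}):

\medskip
\textbf{Theorem 3.} \textit{A weak focus of a cubic vector field has order less than $10^{49}$. The Bautin ideal is generated by its first $2^{2^{239}}$ focal values. The same number bounds the limit cycles which can bifurcate, among real cubic fields, from a weak focus or a linear type center.}
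\medskip

These numbers are presumably very far from the true ones. We do not list the components of the center variety, and we prove nothing in degree $d\geq4$: our construction replaces a form of degree $d$ by one of degree $2d-3$, and so it closes up only for $d\leq3$.

The unfoldings that we use are those of Suwa \cite{Suwa}. That the tangencies of a plane with a foliation of higher dimension are centers is classical. It was used by Cerveau and Lins Neto \cite{CL} to study foliations of projective spaces, and Movasati \cite{Mov} discusses it as a source of center conditions. Theorem 1 is a converse in degree three. The first bound of Theorem 3 relies on a multiplicity estimate of Gabrielov \cite{Gab}, and the proof of the second follows the method of Novikov and Yakovenko \cite{NY}.

\section{The first order unfoldings of a cubic form}

We work over a commutative $\Q$-algebra $S$. The differential $d$ acts on $x$ and $y$ only. The degree of a form is the largest degree of its coefficients, and $O(m)$ stands for a series or a form whose coefficients have order at least $m$ in $(x,y)$. For $\omega=M\,dx+N\,dy$ and $X=N\partial_x-M\partial_y$ we have
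$$\omega\wedge d\Phi=-X(\Phi)\,dx\wedge dy,\qquad d\omega=\Delta\,dx\wedge dy,\quad\mbox{where } \Delta=N_x-M_y.$$
If $M,N$ is a regular sequence in $S[[x,y]]$, every form $\alpha$ with $\omega\wedge\alpha=0$ is a multiple of $\omega$. We shall call this fact \textit{division}.

\begin{defi}
A first order unfolding of $\omega$ is a pair $(h,\eta)$, made of a function and a one-form, such that
\begin{equation}\label{E}
h\,d\omega+\omega\wedge dh=\omega\wedge\eta.
\end{equation}
\end{defi}

The Frobenius condition for the form $\omega_t+h_t\,dt$ in three variables says exactly that $(h_t,\partial_t\omega_t)$ is a first order unfolding of $\omega_t$. Equation (\ref{E}) is linear in $(h,\eta)$. For a vector field $Y$ and a constant $c$, it is satisfied by the \textit{trivial} pair
\begin{equation}\label{trivial}
\big(\omega(Y),\ L_Y\omega+c\,\omega\big).
\end{equation}
Indeed $\omega(Y)\,d\omega=\omega\wedge i_Yd\omega$ in dimension two.

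To produce other pairs, it suffices to find $h$ and $\beta$ with $\omega\wedge\beta=h\,d\omega$, and to take $\eta=dh+\beta$. The degrees are controlled by the following form of Max Noether's theorem.

\begin{lem}\label{noether}
Let $\Lambda=\C[t]/(t^{k+1})$ and let $M,N\in\Lambda[x,y]$ have degree at most $d$. Suppose that modulo $t$ they are coprime, non constant, and not both of degree less than $d$. Let $Z\subset\PP^2_\Lambda$ be defined by their homogenizations of degree $d$. Identify the polynomials of degree at most $m$ with the sections of $\OO(m)$.
\begin{enumerate}
\item A section of $\OO(m)$ which vanishes on $Z$ equals $\alpha M+\alpha'N$, with $\alpha,\alpha'$ of degree at most $m-d$.
\item If $\alpha M+\alpha'N=0$ with $\alpha,\alpha'$ of degree at most $d$, then $(\alpha,\alpha')=c\,(N,-M)$ with $c\in\Lambda$.
\item If $m\geq2d-2$, every section of $\OO_Z(m)$ extends to a section of $\OO(m)$.
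\end{enumerate}
\end{lem}

\begin{proof}
The homogenizations form a regular sequence modulo $t$, hence also over $\Lambda$ by flatness. So the Koszul complex
$$0\to\OO(m-2d)\to\OO(m-d)^2\to\mathcal I_Z(m)\to0$$
is exact. Since $H^1(\OO(j))=0$ for all $j$, it stays exact on global sections, which gives (1) and (2). Moreover $H^1(\mathcal I_Z(m))$ injects into $H^2(\OO(m-2d))$, which vanishes for $m\geq2d-2$. This gives (3).
\end{proof}

For the general form $\omega=M\,dx+N\,dy$ of the introduction, over $S=\RR$, we can be explicit. The terms of degree three of $F$ are
$$\tfrac13b_2x^3-(a_0-b_1)x^2y+(a_1-b_0)xy^2+\tfrac13a_2y^3,$$
and the coefficient of $x^2y^2$ in $X(F)$ is
\begin{equation}\label{g1}
g_1=A_1-B_1-a_0a_1+b_0b_1.
\end{equation}
Write $N=n_1x+n_2y$, $M=m_1x+m_2y$ and $\Delta=\delta_1x+\delta_2y$, with
\begin{align*}
n_1&=1+a_0x+a_1y+A_0x^2+A_1xy+A_2y^2,& n_2&=a_2y+A_3y^2,\\
m_2&=1+b_1x+b_0y+B_2x^2+B_1xy+B_0y^2,& m_1&=b_2x+B_3x^2,
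\end{align*}
\begin{align*}
\delta_1&=2a_0-b_1+(3A_0-B_2)x+(A_1-B_1)y,\\
\delta_2&=a_1-2b_0+(A_1-B_1)x+(A_2-3B_0)y.
\end{align*}
We set $\theta=y\,dx-x\,dy$ and
\begin{align*}
D&=n_1m_2-n_2m_1,\\
\beta&=(\delta_2m_1-\delta_1m_2)\,dx+(\delta_2n_1-\delta_1n_2)\,dy,\\
\mu_1&=3B_2-A_0+a_0b_1-b_1^2-3a_1b_2,\\
\mu_2&=3A_2-B_0+a_1b_0-a_1^2-3a_2b_1,\\
\kappa&=A_1+B_1+a_0b_0-a_1b_1-a_2b_2-a_0a_1-b_0b_1,\\
Y&=(b_0-2a_1-\tfrac12\mu_2y)\,\partial_x+(a_0-2b_1-\tfrac12\mu_1x)\,\partial_y.
\end{align*}

\begin{prop}\label{explicit}
The pair
$$h=D+\omega(Y),\qquad \eta=dD+\beta+L_Y\omega-\kappa\,\omega$$
is a first order unfolding of $\omega$. It satisfies $h(0)=1$, $\deg h\leq4$, $\deg\eta\leq3$ and $\eta=-g_1\theta+O(2)$.
\end{prop}

\begin{proof}
Cramer's rule gives $Nm_2-Mn_2=xD$ and $Mn_1-Nm_1=yD$. Hence $\omega\wedge\beta=D\,d\omega$, and $(D,dD+\beta)$ satisfies (\ref{E}). The pair $(h,\eta)$ differs from it by a trivial pair (\ref{trivial}). The $m_i$ and $n_i$ have degree at most two, while the $\delta_i$ and $Y$ have degree at most one. This gives the bounds on the degrees, and clearly $h(0)=1$.

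It remains to compute the one-jet of $\eta$. We have
\begin{align*}
D={}&1+(a_0+b_1)x+(a_1+b_0)y+(A_0+B_2+a_0b_1)x^2\\
&+(A_1+B_1+a_0b_0+a_1b_1-a_2b_2)xy+(A_2+B_0+a_1b_0)y^2+O(3).
\end{align*}
The constant term of $dD+\beta$ is $(2b_1-a_0)\,dx+(2a_1-b_0)\,dy$. It is cancelled by $L_{Y_0}\omega$, where $Y_0$ is the constant part of $Y$. Collecting the linear terms, we find
$$dD+\beta+L_{Y_0}\omega=\mu_1x\,dx+\mu_2y\,dy+(\kappa-g_1)\,y\,dx+(\kappa+g_1)\,x\,dy+O(2).$$
The linear part of $Y$ adds $-\mu_1x\,dx-\mu_2y\,dy+O(2)$, and the term $-\kappa\omega$ adds $-\kappa\,d(xy)+O(2)$. What is left is $-g_1\theta+O(2)$.
\end{proof}

The form $\eta+g_1\theta$ has only quadratic and cubic terms. It therefore has one coefficient for each of the fourteen generators of $\RR$.

\begin{defi}\label{xi}
We denote by $\xi$ the derivation of $\RR$ such that, acting on the coefficients of $\omega$,
$$\xi(\omega)=\eta+g_1\theta.$$
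\end{defi}

For instance, $\xi(A_1)$ is the coefficient of $x^2y\,dy$ in $\eta$. The coefficients of $D$, $\beta$, $Y$ and $\kappa$ have degree at most two in the generators of $\RR$. So those of $\xi$ have degree at most three.

\section{A geometric criterion for integrability}

In this section the singularity is an arbitrary isolated one.

\begin{thm}\label{geom}
Let $\omega=M\,dx+N\,dy$ be a complex polynomial form of degree $d\leq3$, with $M$ and $N$ coprime and vanishing at the origin. The following are equivalent:\\
(1) the germ of $\omega$ at the origin is integrable;\\
(2) there exist a form $\omega_t$ of degree at most $d$ and a polynomial $h_t$ of degree at most $d+1$, with coefficients in $\C[[t]]$, such that $\omega_0=\omega$, $h_0(0)\neq0$, and $\omega_t+h_t\,dt$ satisfies the Frobenius condition.
\end{thm}

\begin{proof}
Assume (2). The form $\omega_t+h_t\,dt$ does not vanish at the origin of $\C^3$. By the formal Frobenius theorem, it is the product of a unit by an exact form. Restricting to $t=0$ we get $\omega=u\,df$ with formal series $u$ and $f$, and $u(0)\neq0$. By Malgrange's theorem \cite{Mal1}, a holomorphic form which admits such a formal expression, and whose singular set has codimension at least two, admits a convergent one.

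Assume (1). We build the family by induction on $k\geq0$. Put $\Lambda_k=\C[t]/(t^{k+1})$. At step $k$ we have a form $\omega_t$ over $\Lambda_k$, of degree at most $d$ and equal to $\omega$ modulo $t$, together with a series $f$ and a unit $u$ of $\Lambda_k[[x,y]]$ such that $\omega_t=u\,df$. The scheme $Z$ of lemma \ref{noether} is the disjoint union of its component $Z^0$ at the origin and of a remainder $Z'$. Let $e$ be the section of $\OO_Z(d+1)$ which equals $1$ on $Z^0$ and $0$ on $Z'$. At step $k$ we also have a polynomial $h$ of degree at most $d+1$, defined modulo $t^k$, such that modulo $t^k$:\\
(i) $h|_Z=e$;\\
(ii) $(h,\partial_t\omega_t)$ is a first order unfolding of $\omega_t$;\\
(iii) $h=u\,\partial_tf$.\\
For $k=0$ these three conditions are empty, and the data are given by (1).

Since $d\leq3$, we have $d+1\geq2d-2$. By lemma \ref{noether}(3) there is a polynomial $h'$ over $\Lambda_k$, of degree at most $d+1$, with $h'|_Z=e$. Modulo $t^k$ the difference $h'-h$ vanishes on $Z$, so by lemma \ref{noether}(1) it is a combination of the coefficients of $\omega_t$. Subtracting a lift of this combination, we may assume that $h'$ extends $h$. We call it $h$ again.

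The equality $\omega_t=u\,df$ gives
\begin{equation}\label{du}
d\omega_t=u^{-1}du\wedge\omega_t .
\end{equation}
Thus $\Delta$ vanishes on $Z^0$, and the section $h\Delta$ of $\OO(2d)$ vanishes on the whole of $Z$. By lemma \ref{noether}(1) there is a form $\beta$ of degree at most $d$ with $\omega_t\wedge\beta=h\,d\omega_t$. Then $\eta=dh+\beta$ has degree at most $d$, and $(h,\eta)$ satisfies (\ref{E}) over $\Lambda_k$. By (ii) we have $\omega_t\wedge(\eta-\partial_t\omega_t)=0$ modulo $t^k$. Using lemma \ref{noether}(2), we subtract a constant multiple of $\omega_t$ from $\eta$ so that $\eta=\partial_t\omega_t$ modulo $t^k$.

We now extend $\omega_t$ and $f$ to $\Lambda_{k+1}$ by requiring, modulo $t^{k+1}$,
$$\partial_t\omega_t=\eta,\qquad \partial_tf=h/u.$$
This is compatible with the terms already known. From (\ref{du}) and (\ref{E}) we get, modulo $t^{k+1}$,
\begin{align*}
\partial_t(\omega_t\wedge df)&=\eta\wedge df+\omega_t\wedge d(h/u)\\
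&=u^{-1}\big(-\omega_t\wedge\eta+\omega_t\wedge dh+h\,d\omega_t\big)=0 .
\end{align*}
Hence $\omega_t\wedge df=0$ over $\Lambda_{k+1}$. The sequence $f_x,f_y$ is regular modulo $t$, since the singularity is isolated, and so it is regular over $\Lambda_{k+1}$. By division, $\omega_t=u\,df$ for a unique series $u$, which extends the previous one. This completes step $k+1$. In the limit, (ii) is the Frobenius condition and (i) gives $h_0(0)=1$.
\end{proof}

\begin{cor}\label{decide}
There is an algorithm which decides whether a one-form of degree at most three with algebraic coefficients is integrable at an isolated singular point.
\end{cor}

\begin{proof}
Move the point to the origin. A common factor of $M$ and $N$ is a unit there, and we divide by it. Condition (2) of theorem \ref{geom} is then a finite system of algebraic differential equations in the single variable $t$. Its unknowns are the coefficients of $(\omega_t-\omega)/t$, those of $h_t$, and the inverse of $h_t(0)$.

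Denef and Lipshitz \cite[Theorem 3.1]{DL} gave an algorithm which decides whether such a system, with coefficients in $\Q[t]$, has a solution in $\C[[t]]$. To reduce to rational coefficients, we treat a generator of the field of definition of $\omega$ as one more unknown, constant and annihilated by its minimal polynomial. The choice of the root is irrelevant, since the automorphisms of $\C$ act on formal solutions.
\end{proof}

For the quasi-homogeneous germs of \cite{Paul} which are defined by a cubic field, this decides whether the formal invariant introduced there is zero.

\section{An algorithmic criterion for a center}

We return to the general cubic form $\omega$ over $\RR$. We write $X_1=x\partial_x-y\partial_y$ for the linear part of $X$.

\begin{lem}\label{resonant}
Let $S=\RR/I_k$, and let $\Phi\in S[[x,y]]$ and $c\in S$ satisfy
$$X(\Phi)=c\,(xy)^{k+1}+O(2k+3).$$
Then $c=0$.
\end{lem}

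\begin{proof}
Over $S$ we have $X(F)=O(2k+4)$. So we may subtract from $\Phi$ any polynomial in $F$, and assume that $\Phi$ contains no monomial $(xy)^j$ with $j\leq k$. If the lowest homogeneous part of $\Phi$ had degree less than $2k+2$, it would be killed by $X_1$. It would then be such a monomial, because $X_1(x^iy^j)=(i-j)x^iy^j$ and $S$ contains $\Q$. Hence $\Phi=O(2k+2)$, and $c\,(xy)^{k+1}$ lies in the image of $X_1$. This forces $c=0$.
\end{proof}

\begin{thm}\label{rec}
For every $k\geq1$ we have $\xi(g_k)\equiv(k+2)\,g_{k+1}$ modulo $I_k$.
\end{thm}

\begin{proof}
We argue by induction on $k$. Thus $\xi(g_j)\in I_{j+1}\subset I_k$ for $j<k$. Apply $\xi$ to the coefficients of the identity
$$\omega\wedge dF=-\sum_{j\geq1}g_j\,(xy)^{j+1}\,dx\wedge dy,$$
and then reduce modulo $I_k$. From now on we compute over $S=\RR/I_k$. There $g_1=0$, so $\xi(\omega)=\eta$, where $(h,\eta)$ is the unfolding of proposition \ref{explicit}. We obtain
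\begin{equation}\label{varied}
\eta\wedge dF+\omega\wedge d(\xi F)=-\xi(g_k)\,(xy)^{k+1}\,dx\wedge dy+O(2k+4).
\end{equation}

We first compare $dF$ with $\omega$. Over $S$ we have
$$\omega\wedge dF=-g_{k+1}(xy)^{k+2}\,dx\wedge dy+O(2k+6),\qquad \omega\wedge\theta=-2xy\,dx\wedge dy+O(3).$$
The series $N=x+\cdots$ and $M=y+\cdots$ are formal coordinates over $S$. Hence every two-form which is $O(m+1)$ is the product of $\omega$ by a one-form which is $O(m)$. We can therefore find a form
$$\sigma=\tfrac12\,g_{k+1}(xy)^{k+1}\theta+O(2k+4)$$
such that $\omega\wedge\sigma=\omega\wedge dF$. By division there is a series $\rho$ with
$$dF=\rho\,\omega+\sigma .$$
Differentiating, we get
\begin{equation}\label{dsigma}
d(\rho\,\omega)=-d\sigma=(k+2)\,g_{k+1}(xy)^{k+1}\,dx\wedge dy+O(2k+3).
\end{equation}

Next we multiply the unfolding equation (\ref{E}) by $\rho$, and rewrite it as
$$\rho\,\omega\wedge\eta=h\,d(\rho\,\omega)+\omega\wedge d(\rho h).$$
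Since $\eta\wedge\sigma=O(2k+3)$ and $h(0)=1$, this identity and (\ref{dsigma}) give
\begin{align*}
\eta\wedge dF&=-\rho\,\omega\wedge\eta+\eta\wedge\sigma\\
&=-(k+2)\,g_{k+1}(xy)^{k+1}\,dx\wedge dy-\omega\wedge d(\rho h)+O(2k+3).
\end{align*}
We substitute this in (\ref{varied}) and find
$$X(\xi F-\rho h)=\big(\xi(g_k)-(k+2)\,g_{k+1}\big)(xy)^{k+1}+O(2k+3).$$
By lemma \ref{resonant} the coefficient on the right vanishes in $S$.
\end{proof}

\begin{cor}\label{stop}
For every $k\geq1$ the following hold.\\
(1) We have $\xi(I_k)\subset I_{k+1}$ and $\xi^k(g_1)\equiv\frac{(k+2)!}{2}\,g_{k+1}$ modulo $I_k$. In particular $I_k=\big(g_1,\xi(g_1),\dots,\xi^{k-1}(g_1)\big)$.\\
(2) If $g_{k+1}\in I_k$, then $I=I_k$. The same is true in any localization of $\RR$ or of $\RR\otimes\C$.
\end{cor}

\begin{proof}
The inclusion in (1) follows from the theorem and the Leibniz rule, and the congruence follows by induction on $k$. If $g_{k+1}\in I_k$, then $I_k$ is stable under $\xi$. It contains all the $\xi^j(g_1)$, and these generate $I$ by (1). The argument applies to a localization because $\xi$ extends to it.
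\end{proof}

This is the algorithm announced in the introduction. Compute $g_1,g_2,\dots$, or the iterates of $\xi$ on $g_1$, and test at each step with a Gr\"obner basis whether the new element belongs to the ideal of the preceding ones. Since $\RR$ is noetherian the test eventually succeeds, and the ideal obtained at that moment is $I$.

\begin{rmq}
The stopping rule also applies to any subfamily to which $\xi$ is tangent, such as the quadratic fields or the fields without quadratic terms. Our proof does not give it for an arbitrary subfamily.
\end{rmq}

\begin{rmq}
The case $k=1$ can be checked by hand on two examples. If there are no quadratic terms, definition \ref{xi} gives $\xi(g_1)\equiv3(B_0B_2-A_0A_2)$ modulo $g_1$, and a direct computation gives $g_2\equiv B_0B_2-A_0A_2$. At the field $N=x+a_1xy$, $M=y+b_2x^2$ one finds $g_1=0$, $\xi(g_1)=-2a_1^3b_2$ and $g_2=-\frac23a_1^3b_2$.
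\end{rmq}

\section{Relationship between the two criteria, and explicit bounds}

We now regard $\xi$ as a polynomial vector field on the space $\C^{14}$ of cubic fields. For a point $p$ of this space, let $p(t)$ be the trajectory with $p(0)=p$.

\begin{prop}\label{flow}
The point $p$ is a weak focus of order $k$ if and only if $g_1(p(t))$ vanishes to order exactly $k-1$ at $t=0$. It is a center if and only if $g_1(p(t))$ vanishes identically. In that case $\omega_{p(t)}+h_{p(t)}\,dt$ is a holomorphic form on the product of $\C^2$ with a disc, which satisfies the Frobenius condition and does not vanish at the origin.
\end{prop}

\begin{proof}
The derivatives of $g_1(p(t))$ at $t=0$ are the numbers $\xi^j(g_1)(p)$. So the first two statements follow from corollary \ref{stop}(1). If the trajectory lies in $\{g_1=0\}$, then $\partial_t\omega_{p(t)}=\eta_{p(t)}$, and we apply proposition \ref{explicit}.
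\end{proof}

At a center, the family of theorem \ref{geom} can thus be chosen convergent, and it is given by the flow of $\xi$. The center variety is the largest subset of the quadric $\{g_1=0\}$ which is invariant under this flow. To prove that an algebraic family consists of centers, it is enough to find a subvariety of this quadric which contains it and to which $\xi$ is tangent. Such a subvariety always exists when the family does consist of centers.

\medskip

To bound the order of a weak focus we use the following theorem of Gabrielov \cite{Gab}. \textit{Consider a vector field on $\C^n$ with polynomial coefficients of degree at most $q$, and a point where it does not vanish. If a polynomial of degree $r$ is not identically zero on the trajectory through this point, its order of vanishing there is at most}
$$2^{2n-1}\sum_{i=1}^n\big(r+(i-1)(q-1)\big)^{2n}.$$

\begin{thm}\label{order}
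A weak focus of a real or complex cubic vector field has order less than $10^{49}$.
\end{thm}

\begin{proof}
If $\xi$ vanishes at $p$, the trajectory is constant and the order is one. Otherwise we combine proposition \ref{flow} with Gabrielov's theorem, for $n=14$, $q=3$ and $r=2$. The order is at most
$$1+2^{55}\sum_{i=1}^{14}i^{28}\ \leq\ 1+2^{55}\cdot14^{28}\Big(1+\frac{14}{29}\Big)\ <\ 10^{49}.\qedhere$$
\end{proof}

The sharper multiplicity estimates of Binyamini \cite{Bin} would lower this number.

\medskip

Limit cycles require a bound on the ideal itself and not only on its zero set. For an ideal $J$ of a noetherian ring $T$ and a prime $\mathfrak p$, let $\operatorname{mult}_J(\mathfrak p)$ be the length of the largest submodule of finite length of $(T/J)_{\mathfrak p}$. We use two estimates from \cite[Proposition 3.6 and Theorem 3.7]{BM}. \textit{Let $J$ be a homogeneous ideal of $\C[z_0,\dots,z_n]$, generated in degrees at most $r$. Its regularity is at most $(2r)^{2^{n-1}}$. For each $s\geq0$, the sum of the numbers $\operatorname{mult}_J(\mathfrak p)\deg V(\mathfrak p)$, over the primes which define a projective variety of dimension $s$, is at most $\operatorname{reg}(J)^{n-s}$.}

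Homogenizing a set of generators, we deduce that an ideal $J$ of $\C[z_1,\dots,z_n]$ generated in degrees at most $r$ satisfies, for every prime $\mathfrak p$,
\begin{equation}\label{mult}
\operatorname{mult}_J(\mathfrak p)\leq(2r)^{\,n\,2^{n-1}}.
\end{equation}

\begin{thm}\label{index}
We have $I=I_m$ for $m=2^{2^{239}}$. At most $m$ limit cycles bifurcate from a singular point with non zero purely imaginary eigenvalues of a real cubic field, under perturbation among cubic fields.
\end{thm}

\begin{proof}
We may extend the scalars to $\C$. Let $W_k\subset\C^{14}$ be the support of the module $I/I_k$. These algebraic sets decrease with $k$. The first one is contained in $\{g_1=0\}$, so it has dimension at most $13$.

By corollary \ref{stop}(1), the ideal $I_k$ is generated by the $\xi^j(g_1)$ with $j<k$. Their degrees are at most $2k$, since $g_1$ has degree two and $\xi$ raises degrees by at most two. Let $\mathfrak p$ be the prime of an irreducible component of $W_k$. The module $(I/I_k)_{\mathfrak p}$ has finite length, and by (\ref{mult}) this length is at most
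$$\lambda(k)=(4k)^{14\cdot2^{13}}.$$
By corollary \ref{stop}(2), the chain
$$(I_k)_{\mathfrak p}\subset(I_{k+1})_{\mathfrak p}\subset\cdots\subset I_{\mathfrak p}$$
increases strictly until it reaches $I_{\mathfrak p}$. It therefore reaches it within $\lambda(k)$ steps. So $W_{k+\lambda(k)}$ contains no component of $W_k$, and it is either empty or of smaller dimension.

Put $k_0=1$ and $k_{i+1}=k_i+\lambda(k_i)$. Then $W_{k_{14}}$ is empty, that is, $I=I_{k_{14}}$. Since $14\cdot2^{13}+2\leq2^{17}$, we have $4k_{i+1}\leq(4k_i)^{2^{17}}$. Hence
$$4k_{14}\leq4^{2^{238}}=2^{2^{239}}.$$

The last assertion follows from Bautin's classical argument \cite{Bau}, in the form given in \cite[\S6.2]{RS}: if the first $m$ focal values generate the Bautin ideal of the complex family, then at most $m$ limit cycles bifurcate from the origin in the corresponding real family, perturbations of the linear part included.
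\end{proof}

\section{Open problems}

For cubic fields, the following questions remain:
\begin{itemize}
\item Find the first $k$ such that $g_{k+1}\in I_k$. This is now a finite computation, but we have not carried it out.
\item Describe the invariant subvarieties of $\xi$ which are contained in the quadric $\{g_1=0\}$. By proposition \ref{flow}, the conjecture of \cite{Zol1} is a statement about these subvarieties, and about the foliations in dimension three which they carry.
\item Find stopping rules for the other integrable germs: the saddles of resonance $p:-q$, and the formally Liouvillian germs characterized in \cite{Paul}.
\end{itemize}
In higher degree one may ask:
\begin{itemize}
\item For $d\geq4$ the interpolation of lemma \ref{noether}(3) is obstructed, by conditions dual to the curves of degree $d-4$. For which centers does theorem \ref{geom} still hold?
\item Is the center problem decidable in every degree?
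\end{itemize}

\end{document}
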